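\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hit}{\mathfrak{h}}

\begin{document}
\title{Conformal invariance of critical long-range percolation below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that critical long-range percolation has a conformally invariant scaling limit slightly below its upper critical dimension. The model is spread-out independent percolation on a Poisson process in $\R^d$, $2\le d\le5$, with connection probabilities decaying like $|x-y|^{-d-\alpha}$ and $\alpha$ slightly larger than $d/3$. We show that all rescaled connection functions converge, without passing to subsequences, and that the limits are M\"obius covariant. The collection of cluster measures converges to a M\"obius invariant limit. The limit is interacting: its three-point function has Polyakov's form, with a structure constant of order $\sqrt{3\alpha-d}$.

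The main step shows that a local perturbation is forgotten at a rate that can be summed over all of its possible positions, except for two numerical coefficients. Criticality controls one coefficient and a monotonicity argument controls the other. The proof uses cluster explorations and correlation inequalities, and no field-theoretic representation.
\end{abstract}

\section{Introduction}

Critical percolation is expected to have a scaling limit in every dimension. Above the upper critical dimension, large clusters barely feel one another, and the limit is that of a branching process. Below it they interact, and the limit is predicted to be conformally invariant \cite{Pol}. For site percolation on the triangular lattice this is a theorem \cite{Sm,CN,Ca}, whose proof relies on planarity. In dimensions $d\ge3$, where the conformal maps are the M\"obius transformations, there is no counterpart of that proof.

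One principle available both in the plane and in high dimensions is that a long open arm forgets the conditions imposed at its far end. It underlies H.~Kesten's construction of the incipient infinite cluster \cite{K}. S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe \cite{CCHS} established it in high dimensions, with arbitrary targets and obstacles, as a tool for studying scaling limits. We develop a quantitative form of this principle for signed perturbations. A conformal map changes the microscopic structure of a model near every point. If each local change is forgotten at distance $r$ at a rate $o(r^{-d})$, then all of them together are invisible in the limit.

We carry this out for long-range percolation, where the distance to the upper critical dimension is a continuous parameter. Fix $d\in\{2,3,4,5\}$, and for $\eps>0$ set
\[\alpha=\frac{d+\eps}3,\qquad \Delta=\frac{d-\alpha}2,\qquad D=\frac{d+\alpha}2 .\]
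The upper critical dimension is $3\alpha=d+\eps$. Let $\varpi$ be a smooth, radial, nonincreasing probability density supported in the ball $B_{1/2}$, and put $p=\varpi*\varpi$. Define
\begin{equation}\label{eq:J}
r_s=e^{s/\alpha},\qquad p_s(x)=r_s^{-d}p(x/r_s),\qquad J(x)=\int_0^\infty e^{-s}p_s(x)\,ds .
\end{equation}
For $|x|\ge1$, $J(x)$ is a constant multiple of $|x|^{-d-\alpha}$. The vertices of our graph form a Poisson process of intensity $\lambda$ in $\R^d$. Each pair $x,y$ is joined independently with probability $1-\exp(-J(x-y)/L)$. Here $L$ is the spread-out parameter. We write $\lambda_c$ for the critical intensity for the existence of an infinite cluster.

\subsection{Main results}

Let $\pi$ be a partition of $\{1,\dots,n\}$ with no singletons. Add vertices at $x_1,\dots,x_n$, and let $P_\pi(x_1,\dots,x_n)$ be the probability that the clusters partition them exactly according to $\pi$. We write $|f'|$ for the local scale factor of a M\"obius transformation $f$.

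\begin{theorem}\label{thm:main}
There are $\eps_0,L_0>0$, depending only on $d$ and $p$, such that the following holds for $0<\eps\le\eps_0$, $L\ge L_0$ and $\lambda=\lambda_c$. For every $\pi$, the measures
\[r^{n\Delta}P_\pi(rx_1,\dots,rx_n)\,dx_1\cdots dx_n\]
converge vaguely on $(\R^d)^n$ as $r\to\infty$. The limit $\cT_\pi$ is M\"obius covariant:
\begin{equation}\label{eq:cov}
\int\prod_i\phi_i(x_i)\,d\cT_\pi=\int\prod_i|f'(x_i)|^{D}\phi_i(f(x_i))\,d\cT_\pi
\end{equation}
whenever $f$ is a M\"obius transformation and all $\phi_i$ and $\phi_i\circ f$ belong to $C_c(\R^d)$. The limiting two- and three-point functions have densities
\[\frac{C_2}{|x_1-x_2|^{2\Delta}}\qquad\text{and}\qquad\frac{C_3}{|x_1-x_2|^{\Delta}|x_2-x_3|^{\Delta}|x_3-x_1|^{\Delta}},\]
with $C_2,C_3>0$ and $c\eps\le C_3^2/C_2^3\le C\eps$. The constants $c,C>0$ depend only on $d$ and $p$.
\end{theorem}

In terms of densities, \eqref{eq:cov} reads $\cT_\pi(x)=\prod_i|f'(x_i)|^\Delta\,\cT_\pi(f(x))$. Our second result concerns the clusters themselves. To a cluster $\mathcal C$ we associate the measure $\mu^r_{\mathcal C}=r^{-D}\sum_{x\in\mathcal C}\delta_{x/r}$.

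\begin{theorem}\label{thm:main2}
Under the same assumptions, let $\phi_1,\dots,\phi_m\in C_c^\infty(\R^d)$ be nonnegative. The vectors $(\mu^r_{\mathcal C}(\phi_1),\dots,\mu^r_{\mathcal C}(\phi_m))$, indexed by all clusters $\mathcal C$, form a point process on $[0,\infty)^m\setminus\{0\}$ which converges in law as $r\to\infty$. The limit law is unchanged when each $\phi_i$ is replaced by $|f'|^D\phi_i\circ f$, for $f$ as in \eqref{eq:cov}.
\end{theorem}

The results are perturbative in $\eps$ and $1/L$. They use the continuous symmetries of the Poisson process, and we make no claim about lattice models. We do not obtain a rate of convergence, or prove that the limit is independent of $L$ and $p$.

\subsection{Previous results and motivation}

In the plane, conformal invariance is due to S.~Smirnov \cite{Sm}, and the full scaling limit to F.~Camia and C.~Newman \cite{CN}. The planar analogue of Theorem~\ref{thm:main} was proved by Camia \cite{Ca}, and that of Theorem~\ref{thm:main2} by Camia, R.~Conijn and D.~Kiss \cite{CCK}. Above six dimensions, limits of the $k$-point functions were obtained by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS2} and by A.~Blanc-Renaudie and T.~Hutchcroft \cite{BRH}; see also \cite{CCFK}. Those limits are sums of tree diagrams, and are of mean-field type.

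The closest earlier work is Hutchcroft's series on long-range percolation on $\mathbb Z^d$. For $d\ge3\alpha$ and $\alpha<2$ he proves superprocess scaling limits, with logarithmic corrections when $d=3\alpha$ \cite{H1,H3}. In the effectively long-range regime with $d<3\alpha$, he identifies the exponents $\Delta$ and $D$ and estimates the $k$-point functions up to constants \cite{H2}. These results need no small parameter. They do not give convergence or conformal invariance below the upper critical dimension. To our knowledge, Theorems~\ref{thm:main} and \ref{thm:main2} are the first such statements for independent percolation in $d\ge3$.

We take from \cite{H1,H3} the idea of raising a cutoff on edge lengths and bounding the resulting flow by the FKG and BK inequalities. Section~\ref{sec:weak} adapts that method, including its second-order calculation, to our model. For the long-range $\varphi^4$ model, a non-Gaussian fixed point was constructed by D.~Brydges, P.~Mitter and B.~Scoppola \cite{BMS}, and critical exponents were studied by G.~Slade \cite{Sl}. Conformal invariance of the long-range Ising model was derived to all orders of perturbation theory in \cite{PRRZ}. The splitting into unstable, marginal and stable directions comes from the renormalization group literature. So does the idea that conformal invariance follows when the response to a local change of scale is irrelevant; see \cite{DTW}. Our contribution is to realize this picture for percolation. Blanc-Renaudie \cite{BR} has given a different probabilistic renormalization scheme for $d>6$.

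\subsection{Outline of the proof}

We reveal edges of length about $r_t$ at time $t$. In Section~\ref{sec:weak} we show that, at criticality, two nearby large clusters merge at rate of order $\eps$ at all late times. There are about $1/\eps$ such clusters in a box of side $r_t$.

An infinitesimal conformal map changes the mean of an observable $F$ by $\int\sigma(z)\cO_z(F)\,dz$, where $\cO_z$ is a signed perturbation at $z$ and $\sigma$ is affine (Lemma~\ref{lem:ward}). To estimate $\cO_z$, we view $\E F$ as a function of extra masses inserted near $z$, and expand it to fourth order. Increasing $t$ by $\log K$ gains a factor $K^{-1}$ for each derivative, while the volume grows by about $K^3$. Only the quadratic and cubic coefficients can therefore survive.

The difficulty is that explored clusters act as obstacles. Removing an obstacle requires further explorations, which create further obstacles. We close this loop by confining all explorations to a ball, in which arbitrary obstacles are allowed. The FKG inequality shows that a newly explored cluster costs $O(1)$ rather than $1/\eps$. The result is the contraction estimate, Proposition~\ref{prop:contract}.

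In Section~\ref{sec:mono} we identify the two surviving coefficients with the time derivatives of the rescaled susceptibility and of the coupling constant. The first is unstable and bounded, so it never dominates. If the second dominates, it keeps its sign. The coupling is then monotone and bounded, so its derivative is integrable. This gives both convergence and conformal invariance.

\section{Preliminaries and definitions}

\subsection{Notation and useful results}

Each pair of vertices carries a Poisson process of edges, with \emph{labels} $s\ge0$ arriving at rate $L^{-1}e^{-s}p_s(x-y)$. The graph at time $t$ consists of the edges with labels at most $t$.

For $g>0$, the \emph{$(t,g)$-units} are obtained by dividing lengths by $r_t$ and giving each vertex mass $(gL)^{-1/2}r_t^{-D}$. We identify a cluster $b$ with its mass measure, and write $|b|$ for its total mass and $b(\phi)=\int\phi\,db$. In these units, clusters $b\ne b'$ merge at time $t$ at rate $g\,b(p*b')$. Masses rescale in time at rate
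\[\theta=D/\alpha=2-\eps/(2\alpha),\qquad\text{and}\qquad d/\alpha=2\theta-1 .\]

Let $\N_y$ be the multiple of the law of the cluster of a vertex added at $y$ for which the Mecke formula reads
\[g\,\E\sum_bb(\phi)\psi(b)=\int\phi(y)\,\N_y[\psi]\,dy .\]
We put $m_k=\N_0[|b|^{k-1}]$, and let $\tau=\N_0[b]$ be the two-point measure. Unless stated otherwise, these refer to the clusters at time $t$ in $(t,g)$-units. Then $m_2(t)=(\lambda/L)e^{-t}\chi_t$, where $\chi_t$ is the mean number of vertices in the cluster of an added vertex. The \emph{running coupling}
\[g_t=g\,(m_3/m_2^3)^2\]
does not depend on $g$.

We use the standard tools for the random connection model: the Mecke and Russo formulas, the FKG inequality, and the BK inequality for vertex-disjoint paths \cite{MR,HHLM}. We also use \emph{exploration}: given the clusters of finitely many added vertices, the other vertices form a Poisson process, thinned by the probability of having no edge to these clusters, and all unexamined edges are fresh. These facts hold for inhomogeneous intensities and for subfamilies of edges. When $\chi_t<\infty$, the tree-graph inequality \cite{AN} gives exponential tails for cluster sizes at time $t$, which justifies our differentiations in infinite volume. Finally, the infinite cluster is unique, and $\chi_\infty<\infty$ for $\lambda<\lambda_c$ \cite[Chapter 6]{MR}.

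Call $\psi\ge0$ \emph{monotone} if $\psi(b+b')\ge\psi(b)+\psi(b')$. Products $\prod_jb(\phi_j)$ with $\phi_j\ge0$ are examples. We write $\sum^{\ne}$ for a sum over distinct clusters.

\begin{lemma}\label{lem:basic}
Let $X_i=\sum_b\psi_i(b)$ and $X=\sum_b\psi(b)$, with $\psi_i$ and $\psi$ monotone. Then
\begin{gather}
\E\sum\nolimits^{\ne}\prod_i\psi_i(b_i)\le\prod_i\E X_i\le\E\prod_iX_i,\label{eq:sandwich}\\
\operatorname{Var}X\le\E\sum_b\psi^2,\qquad \E(X-\E X)^4\le3\Big(\E\sum_b\psi^2\Big)^2+\E\sum_b\psi^4 .\label{eq:conc}
\end{gather}
\end{lemma}
\begin{proof}
The sums are increasing functions of the graph, so FKG gives the second inequality in \eqref{eq:sandwich}. Given that $b$ is a cluster, the rest of the graph is dominated by an unconditioned copy. This gives the first inequality. It also shows that, for odd $k$,
\[\E(X-\E X)^{k+1}\le\int\psi(b)\,\E\big[(X-\E X+\psi(b))^k-(X-\E X)^k\big]\,n(db),\]
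where $n$ is the intensity measure of the clusters. Take $k=1$ and $k=3$.
\end{proof}

We call the gap in the first inequality of \eqref{eq:sandwich} the \emph{deficit}. By the second inequality, it is at most the sum of the terms of $\E\prod X_i$ in which some clusters coincide.

{\bf A note about constants.} The constants $c,C>0$ depend only on $d$ and $p$, except where further dependence is announced. We always take $\eps+1/L$ sufficiently small.

\subsection{Initial preparation}

An \emph{observable with terminal time $t_1<\infty$} is a polynomial in sums
\begin{equation}\label{eq:obs}
\sum_b\prod_{i=1}^kb(\phi_i),\qquad k\ge2,
\end{equation}
over the clusters at time $t_1$. Each $\phi_i$ is in $C_c^\infty$ or is the constant $1$, and not all are constant. We also allow linear combinations of observables, and absolutely convergent integrals of their translates. For a diffeomorphism $f$, let $F\circ f$ be obtained by replacing each $\phi_i$ by $|\det f'|^{D/d}\phi_i\circ f$.

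In this subsection we use the original length units. Let $\E^z_{m,a}$ refer to the model with an added vertex at $z$, whose mass and edge rates are multiplied by $m$, and which receives additional edges of label $0$ at rate $aL^{-1}p(z-\cdot)$. Define
\[\cO_z(F)=\lambda\Big(-d\,(\E^z_{1,0}F-\E F)+D\,\partial_m\E^z_{m,0}F\big|_{m=1}-\frac\alpha2\,\partial_a\E^z_{1,a}F\big|_{a=0}\Big).\]
Thus $\cO_z(F)=\cO_0(F^z)$, where $F^z$ is $F$ recentred at $z$. The functional $\cO_0$ is invariant under $x\mapsto-x$.

\begin{lemma}\label{lem:ward}
Let $(f_u)$ be a one-parameter group of M\"obius transformations, and let $\sigma=\partial_u|f_u'|$ at $u=0$, which is an affine function. For an observable $F$ with terminal time $t_1$,
\begin{equation}\label{eq:ward}
\partial_u\E[F\circ f_u]\big|_{u=0}=\int\sigma(z)\,\cO_z(F)\,dz+\alpha\,\mathcal I_\sigma(F).
\end{equation}
Here $\mathcal I_\sigma(F)$ is the derivative of $\E F$ in $t_1$, with each new edge $\{x,y\}$ weighted by $\bar\sigma=(\sigma(x)+\sigma(y))/2$. Constant test functions are allowed only when the $f_u$ are dilations.
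\end{lemma}
\begin{proof}
The left side is the derivative of the mean of $F$ in the image of the model under $f_u$. To first order, the image has intensity $\lambda(1-ud\sigma)$ and masses multiplied by $1+uD\sigma$. Let $J^{t_1}$ be the integral in \eqref{eq:J} stopped at $t_1$. Since $|f(x)-f(y)|^2=|f'(x)||f'(y)||x-y|^2$, the derivative of the edge kernel is
\[-\bar\sigma\,(x-y)\cdot\nabla J^{t_1}(x-y)=\bar\sigma\,\big(2DJ^{t_1}-\alpha p+\alpha e^{-t_1}p_{t_1}\big)(x-y).\]
The Mecke and Russo formulas give \eqref{eq:ward}. To justify this, multiply the generating vector field by a smooth cutoff equal to $1$ on a large ball. The perturbation is then compactly supported. The additional terms require a connection at time $t_1$ from the support of $F$ to the exterior of the ball, so they vanish exponentially fast in its radius.
\end{proof}

In particular, let $F_s$ be a fixed expression evaluated in the units of time $s$, with terminal time $s$. Taking $\sigma=1$ gives
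\begin{equation}\label{eq:dil}
\alpha\,\frac{d}{ds}\E F_s=-\int\cO_z(F_s)\,dz .
\end{equation}

\section{Weak coupling on all scales}\label{sec:weak}

Let $a_t(\ell)$ be the $\N_0$-expected mass of the vertices joined to $0$ at time $t$ by some self-avoiding path that leaves $B_\ell$. The goal of this section is the following.

\begin{proposition}\label{prop:weak}
Let $\lambda=\lambda_c$. For all $t\ge0$ we have $|m_2(t)-1|\le0.01$ and $a_t(\ell)\le Ce^{-c\ell}$. For $s\ge t$, the two-point measure at time $s$, expressed in the units of time $t$, satisfies
\begin{equation}\label{eq:tau}
\tau_s\le\tau_t+C(1+|x|)^{\alpha-d}e^{-c|x|r_t/r_s}\,dx .
\end{equation}
There is $t_0=t_0(\eps,L)$ such that for $t\ge t_0$ we have $c\eps\le g_t\le C\eps$ and, in $(t,\eps)$-units,
\begin{equation}\label{eq:expmom}
\N_0\big[|b|e^{c|b|}\big]\le C .
\end{equation}
\end{proposition}

\subsection{Moments and paths}

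Let $Q_j$ be $g^2$ times the mean per unit volume of $\sum^{\ne}b(p*b')|b|^j|b'|$, and let $R_j=m_{j+1}m_2-Q_j$. Lemma~\ref{lem:basic} gives $0\le R_j\le Cg\,m_{j+3}$. Russo's formula gives
\begin{equation}\label{eq:flow}
\dot m_2=m_2^2-m_2-R_1,\qquad \frac{\dot g_t}{g_t}=\frac\eps\alpha-6\Big(\frac{R_2}{m_3}-\frac{R_1}{m_2}\Big).
\end{equation}
Put $\bar g=\eps+1/L$. For now let $\lambda$ be arbitrary, and consider an interval of times starting at $0$ on which
\begin{equation}\label{eq:boot}
|m_2-1|\le\bar g^{1/2},\qquad g_t\le\bar g^{3/4},\qquad|\dot g_t/g_t|\le0.01 .
\end{equation}
Note that $m_2(0)=\lambda/L$ and that $g_0$ is of order $1/L$.

\emph{Masses.} In $(t,g_t)$-units we have $m_3=m_2^3$. By Russo's formula and \eqref{eq:sandwich},
\[\dot m_k\le-\frac k5m_k+\frac12\sum_{j=2}^{k-2}\binom kjm_{j+1}m_{k-j+1},\qquad k\ge4 .\]
Hence $z_j=\sup_tm_{j+1}/j!$ satisfies $z_{k-1}\le C+C\sum_{j=2}^{k-2}z_jz_{k-j}$. This Catalan recursion gives $m_k\le C^kk!$. In particular $|\dot g_t/g_t|\le C(\eps+g_t)$, which improves the third condition in \eqref{eq:boot}.

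\emph{Displacements.} In fixed units, \eqref{eq:sandwich} gives $\partial_t\tau\le\tau*p*\tau$. For even $n$, the quantities $y_n=\int x_1^n\,d\tau/n!$ therefore satisfy
\[\dot y_n\le(2m_2-1-n/\alpha)\,y_n+\sum_{i+j+l=n,\ i,j<n}y_iy_j/l!,\]
with even indices in the sum. Since $\alpha<1.69$, the linear coefficient is at most $-cn$ for $n\ge2$. As before, $y_n\le C^n$, so $\int e^{c|x|}d\tau\le C$. It follows that $\partial_s\tau_s$ has density at most $CR^{\alpha-d}e^{-c|x|/R}$ in the units of time $t$, where $R=r_s/r_t$. Integrating in $s$ gives \eqref{eq:tau}.

\emph{Paths.} Cut a self-avoiding path at time $t+1/4$ at its edges with labels above $t$. By BK, the weight of paths with $n$ pieces is at most $m_2^n(1-e^{-1/4})^{n-1}$, which decays geometrically. Let $k=e^{1/(8\alpha)}$. If the path leaves the ball of radius $k^2\ell$ in the units of time $t$, then either a piece starts outside the ball of radius $(k^2-k)\ell$, or a piece travels distance $k\ell$. Therefore
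\[a_{t+1/4}(\ell)\le Ce^{-c\ell}+Ca_t(k\ell).\]
For times up to $1/4$, we cut at every edge and only the first term is present. Iteration gives $a_t(\ell)\le\sum_jC^{j+1}e^{-ck^j\ell}\le C'e^{-c'\ell}$ for $\ell\ge1$.

\subsection{The flow of the coupling}

\begin{lemma}\label{lem:loop}
There are constants $S,c,C$ such that, under \eqref{eq:boot} and for $t\ge S$,
\[c\,g_t\le R_2/m_3-R_1/m_2\le C\,g_t .\]
\end{lemma}
\begin{proof}
Put $g=g_t$. We use the fixed $(t,g)$-units at all times $t+s$, $s\in[-S,0]$. Constants in the error terms may depend on $S$, and $o(1)$ refers to $\bar g\to0$, uniformly in $t$.

For a frequency $\omega$, let $G,T_1,T_2$ be $g$ times the mean per unit volume of $\sum_b|\hat b(\omega)|^2|b|^j$, for $j=0,1,2$. Let $x$ and $v$ be the values of $G$ and $T_1$ at $\omega=0$. For $j=1,2$, write the deficit of the pair $b(\phi)|b|^j$, $b(\phi')|b|$ as
\[g^{-1}\iint\phi(y+z)\phi'(y)\,\mathcal D_j(dz)\,dy .\]
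By Lemma~\ref{lem:basic}, $\mathcal D_j$ is a positive measure of mass at most $\N_0[|b|^{j+2}]$. Let $D_j$ be its Fourier transform at $\omega$. At $s=0$ we have $R_j=g\,\mathcal D_j(p)$.

Differentiating $D_j$ produces sums over three distinct clusters, which we first reduce to pairs. Using $p=\varpi*\varpi$ and a partition of unity, each such term is an integral of expressions $\E\sum^{\ne}\psi_1(b_1)\psi_2(b_2)\psi_3(b_3)$. Here each $\psi_i$ is a product of at least two factors $b(\phi)$, with $\phi$ bounded and nonnegative, and one of these factors is localized in a unit ball. Write $X_{12}=\sum_b\psi_1\psi_2$, and so on, and let $\mathrm{Def}_{12}$ be the deficit of $\psi_1,\psi_2$. Inclusion--exclusion gives
\begin{gather*}
\E\sum\nolimits^{\ne}\psi_1\psi_2\psi_3=\prod_i\E X_i-\sum_{\rm cyc}\mathrm{Def}_{12}\,\E X_3+\mathcal E,\\
\mathcal E=\E\prod_i(X_i-\E X_i)-\sum_{\rm cyc}\operatorname{Cov}(X_{12},X_3)+2\E X_{123}.
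\end{gather*}
By \eqref{eq:conc}, $|\mathcal E|\le Cg^{-3/2}$. Also, the third central moment is at most
\[\operatorname{Cov}(X_1X_2,X_3)+\E X_1\operatorname{Cov}(X_2,X_3)+\E X_2\operatorname{Cov}(X_1,X_3)\]
in absolute value. By exploration, each covariance is bounded by the terms in which $\psi_3$ shares a cluster with another factor. The same holds with the indices permuted. Cauchy--Schwarz and the decay of $\tau$ then bound $|\mathcal E|$ by $Cg^{-2}e^{-c\ell}$, where $\ell$ is the diameter of the set of localizing balls. So the integral of $|\mathcal E|$ over their relative positions is $o(g^{-2})$. Its contribution to $\dot D_j$ carries a factor $g^2$, and is $o(1)$.

In Russo's formula, a new edge either splits the marked points of one cluster in two, or joins the two clusters. With $\kappa=e^{-s}$ and $P=e^{-s}\hat p(r_s\omega)$, we obtain, up to errors $o(1)$,
\begin{align*}
\dot G&=PG^2, & \dot T_1&=(\kappa x+2PG)T_1,\\
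\dot T_2&=(2\kappa x+2PG)T_2+\kappa vT_1+2PT_1^2, & \dot D_1&=(2\kappa x+2PG)D_1+PT_1^2,\\
\dot D_2&=(3\kappa x+2PG)D_2+(\kappa v+2PT_1)D_1+PT_1T_2 .
\end{align*}
Here $x=e^s+o(1)$ and $v=x^3+o(1)$. Without the errors, the last four equations are solved by
\begin{equation}\label{eq:trees}
T_1=xG^2,\quad T_2=x^3G^2+2x^2G^3,\quad D_1=x^2G^3,\quad D_2=x^4G^3+2x^3G^4 .
\end{equation}

We check that the initial conditions are forgotten. Fix $\omega$. At $s=-S$, the moment bounds give $|1/G-1/x|\le C|\omega|^2e^{-(2/\alpha-1)S}$ for large $S$. They also give $T_1/(xG^2)\to1$ as $S\to\infty$, together with $T_2,|D_1|\le Cx^5$ and $|D_2|\le Cx^7$, where $C$ does not depend on $S$. Divide the discrepancies from \eqref{eq:trees} by the homogeneous solutions $xG^2$, $x^2G^2$, $x^2G^2$ and $x^3G^2$. The quotients have vanishing initial values. They solve a triangular system with coefficients $O(\dot x+\dot G)$, whose integrals are bounded.

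Thus, letting $\bar g\to0$ and then $S\to\infty$, we find that \eqref{eq:trees} holds at $s=0$, with $x=1$ and
\[1/G(\omega)=1+\int_{-\infty}^0e^{-s}\big(1-\hat p(r_s\omega)\big)\,ds .\]
By dominated convergence, $g^{-1}(R_2/m_3-R_1/m_2)$ tends to $2(2\pi)^{-d}\int\hat p\,G^4$. This is positive because $\hat p=\hat\varpi^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Up to time $S$, $g_t$ changes by a bounded factor. Afterwards, \eqref{eq:flow} and Lemma~\ref{lem:loop} give
\begin{equation}\label{eq:logistic}
\eps/\alpha-Cg_t\le\dot g_t/g_t\le\eps/\alpha-cg_t .
\end{equation}
Hence $g_t\le C\bar g$, and \eqref{eq:boot} can only fail through its first condition. At $m_2=1\pm\bar g^{1/2}$, the derivative $\dot m_2=m_2(m_2-1)+O(\bar g)$ points strictly outward. The values of $\lambda/L\in[1-\bar g^{1/2},1+\bar g^{1/2}]$ for which $m_2$ exits upward, and those for which it exits downward, thus form two disjoint, nonempty, relatively open sets. So for some $\lambda$, \eqref{eq:boot} holds forever. The stated estimates follow for this $\lambda$, with $t_0$ provided by \eqref{eq:logistic}.

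For this $\lambda$ we have $\chi_\infty=\infty$, so $\lambda\ge\lambda_c$. By \eqref{eq:tau}, connection probabilities tend to zero at large distances. Uniqueness and FKG exclude an infinite cluster, so $\lambda=\lambda_c$.
\end{proof}

{\bf From now on $\lambda=\lambda_c$, $g=\eps$, and $t\ge t_0$.}

\subsection{Removing the cutoff}

\begin{lemma}\label{lem:infty}
Let $\phi\ge0$ be bounded and integrable. For clusters at time $s\ge t$, measure $b(\phi)$ in the units of time $t$ and $|b|$ in those of time $s$. There are $a>0$ and $C$, depending only on $d$, $p$ and a bound on $\|\phi\|_1+\|\phi\|_\infty$, such that
\[\eps\,\E\sum_b\big(e^{ab(\phi)}-1\big)|b|e^{c|b|}\le Ce^{-0.9(s-t)},\qquad\eps\,\E\sum_b\big(e^{ab(\phi)}-1\big)\le C .\]
\end{lemma}
\begin{proof}
Let $Y(h)=\eps\,\E\sum_b[(e^{ab(\phi)}-1)e^{h|b|}-ab(\phi)]$, $Z=\partial_hY$, and $U(h)=\N_0[e^{h|b|}-1]$. In the second assertion, as in $Y$, the term linear in $b(\phi)$ is understood to be subtracted; it does not depend on the edges. Russo's formula and \eqref{eq:sandwich} give, coefficient by coefficient in $(a,h)$,
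\[\partial_sY\le(U-\theta h)Z+CZ^2,\qquad \partial_sZ\le(U'-\theta)Z+(U-\theta h+2CZ)\,\partial_hZ .\]
These inequalities remain true when $Y$ is truncated at any total degree, so finiteness is not an issue. By \eqref{eq:expmom} we can fix $h>0$ with $U'(h)\le1.05$. For small $a$, we have $2CZ(h)\le h/2$ at $s=t$. As long as this persists, $\partial_sZ(h)\le-0.9Z(h)$. It therefore persists forever, which proves the first bound. The second follows from $\partial_sY(0)\le CZ(0)^2$.
\end{proof}

We will use the second bound in the form
\begin{equation}\label{eq:infty}
\eps\,\E\sum_bb(\phi)^k\le C^kk!,\qquad k\ge2,\quad t\le s\le\infty .
\end{equation}

\section{Exploration and contraction lemmas}\label{sec:contract}

Fix a small $\delta>0$, to be chosen last, and put
\[K=e^T=\eps^{-\delta},\qquad t'=t+T,\qquad A=\log^2(1/\eps).\]
We write $X\lesssim Y$ if $X\le(\log1/\eps)^CY$. Exponents in expressions $K^C$ never depend on $\delta$. A quantity is \emph{negligible} if it is $O(\eps^{10})$. Since $\eps\log K\to0$, we have $K^\theta\asymp K^2$ and $K^{d/\alpha}\asymp K^3$.

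\subsection{Early clusters and regularity}

We need an exploration that stays in a ball. In the units of time $t$, let
\[h(x)=\min\{1,(A-|x|)_+\},\qquad w=h^{-\varkappa},\qquad\varkappa=2(d+\alpha).\]
An edge $\{x,y\}$ with label $s$ is \emph{$t$-early} if $r_s/r_t\le\min\{h(x),h(y)\}^2$, and \emph{$t$-late} otherwise. Early edges lie in $\Omega_t=\{h^2\ge1/r_t\}\subset B_A$, on which $w$ is bounded. \emph{Early clusters} are the components of the early edges in $\Omega_t$. We call $x$ \emph{central} if $|x|\le A-2$. An edge from a central point is early exactly when $s\le t$.

Let $\eps j(x,y)$ be the rate of late edges between unit masses at $x$ and $y$. A late edge from $x$ has $r_s/r_t\ge h(x)^2/4$, so
\begin{equation}\label{eq:j}
j(x,y)\lesssim w(x)(1+|y|)^{-d-\alpha}.
\end{equation}
For central $x$, the same bound holds for the first two derivatives in $x$. It also holds when the labels are restricted to lie below a given time.

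For a measure $b$ on $\Omega_t$, put $\|b\|=b(w)$. We use the weight
\[W(m)=\exp\big((m/A^{\varkappa+1})^{\gamma}\big),\qquad\gamma=1/(2\varkappa+2).\]
It satisfies $W(m+m')\le W(m)W(m')$, and $(1+m)^k\lesssim W(m)$ for fixed $k$. We abbreviate $W(\|b\|)$ to $W(b)$, and write $W_*$ for any fixed power of $W$.

An \emph{obstacle} is a function $\rho:\R^d\to[0,1]$ equal to $1$ outside $\Omega_t$. Let $\E_\rho$ refer to intensity $\lambda\rho$. We measure the size of an obstacle by
\[\hit(\rho)=\E_1\sum_bf(b)-\E_\rho\sum_bf(b)\ge0,\qquad f(b)=\|b\|^2W(b),\]
where the sums are over early clusters.

\begin{lemma}\label{lem:fkg}
Under $\E_\rho$, explore the early clusters of finitely many added vertices, which may have arbitrary edge rates into $\Omega_t$. Let $\Gamma$ be the total mass measure found, and $\rho'$ the resulting obstacle. For every increasing $\psi\ge0$,
\[\E\big[\psi(\Gamma)\,(\hit(\rho')-\hit(\rho))\big]\le\E[\psi(\Gamma)f(\Gamma)].\]
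\end{lemma}
\begin{proof}
Let $X=\sum_bf(b)$, computed without the added vertices. Since $f$ is monotone, $X\le f(\Gamma)+X'$, where $X'$ is the sum over the unexplored clusters. Given the exploration, $X'$ has mean $\E_{\rho'}X$. By FKG,
\[\E\psi(\Gamma)\cdot\E_\rho X\le\E[\psi(\Gamma)X]\le\E\big[\psi(\Gamma)(f(\Gamma)+\E_{\rho'}X)\big].\qedhere\]
\end{proof}

We now pass to the units of time $t'$, in which $\Omega_t\subset B_1$. A \emph{medium} edge is a $t$-late edge from $\Omega_t$ with label at most $t'$. Medium edges are $t'$-early. A mass at $x\in\Omega_t$, of size one in the units of time $t$, sends medium edges to a cluster $b$ at rate $\eps b(q^x)$. By \eqref{eq:j},
\[q^x\lesssim w(x)\,q,\qquad q(y)=K^2(1+K^{1/\alpha}|y|)^{-d-\alpha}\one_{|y|\le2},\qquad\int q\lesssim K^{-1},\]
where $w(x)$ is the weight at time $t$.

\begin{lemma}\label{lem:reg}
For $t'$-early clusters, and uniformly over obstacles,
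\begin{equation}\label{eq:reg}
\eps\,\E\sum_bb(q)\|b\|W_*(b)\lesssim K^{-1},\qquad\eps\,\E\sum_bb(q)^2W_*(b)\lesssim1 .
\end{equation}
The first quantity is negligible if $\|b\|$ is replaced by $b(w\one_{|x|>A/2})$. If $\rho=1$ outside $\Omega_t$, then its size as an obstacle at time $t'$ satisfies
\begin{equation}\label{eq:old}
\hit(\rho)\lesssim\eps^{-1}K^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
The sums in \eqref{eq:reg} are increasing, so we may ignore the obstacle. Let $\M$ be the measure on triples $(x,y,b)$ obtained by restricting $\eps\,\E\sum_bb(dx)b(dy)$ to pairs joined by a self-avoiding early path that meets $B_2$. Proposition~\ref{prop:weak} and Cauchy--Schwarz give
\[\M(|x|\ge\ell)+\M(|b|\ge\ell)\le Ce^{-c\ell},\qquad\ell\ge0 .\]

Suppose that $h(x)\in[\eta,2\eta]$ with $\eta<1/3$. Define $s$ by $r_s/r_{t'}=9\eta^2$. Until it leaves $x+B_\eta$, the path uses only labels at most $s$. Cut it at its first edge of larger label, if there is one. By BK, the measure of such pairs is at most
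\[CA^d\,e^{s-t'}a_s\big(1/(9\eta)\big)\,(1+Ce^{t'-s})\le CA^de^{-c/\eta}.\]
Since $h(x)<1$ forces $|x|>A-1$, we get $\M(h(x)<1/\ell)\le Ce^{-c(A+\ell)}$ for $\ell\ge1$.

If $(x,y)$ is one of our pairs and $z\in b$, then so is $(z,x)$ or $(z,y)$: follow a path from $z$ to the given path, and continue along it through $B_2$. Since $\|b\|\le\ell^\varkappa|b|+b(w\one_{h<1/\ell})$, Markov's inequality gives
\[\M(\|b\|>2\ell^{\varkappa+1})\le\M(|b|>\ell)+2\ell\,\M\big[w(x)\one_{h(x)<1/\ell}\big]\le Ce^{-c\ell}.\]
Up to negligible errors, even with factors $w(x)w(y)W_*(b)$, we may therefore assume that $|x|,|y|\le A/2$ and $W(b)\le C$. Now \eqref{eq:reg} reduces to bounds on the two-point measure. The first follows from $m_2\le2$, and the second from \eqref{eq:tau}, used in the units of time $t$.

For \eqref{eq:old}, it suffices to delete all of $\Omega_t$. If this splits $b$ into pieces $b_i$, then
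\[f(b)-\sum_if(b_i)\lesssim W_*(b)\Big(\|b\|^2-\sum_i\|b_i\|^2\Big).\]
Every pair counted in the last factor is joined by a self-avoiding path through $\Omega_t$. As above, we may drop the weights. Consider the maximal subpath with labels at most $t$ around a visit to $\Omega_t$. In the units of time $t$, its pair of endpoints has expected mass at most $CA^d/\eps$, by the bound on $a_t$. By BK, continuing each end costs a factor $CK$. The change of units gains $K^{-\theta}$ at each end.
\end{proof}

\subsection{States and norms}

A \emph{state} at time $t$ consists of an obstacle $\rho$ and a finite list $\nu=(\nu_i)$ of finite measures on $\Omega_t$. We put $\|\nu\|=\sum_i\|\nu_i\|$. It defines a model as follows. To the model with intensity $\lambda\rho$, add for each $i$ a vertex with mass measure $\nu_i$, called a \emph{ghost}. Ghosts have only late edges, at the rates $\eps j$ integrated against the masses at the two ends.

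For an observable $F$ with terminal time at least $t$, let $\bar F_t(\rho;\nu)$ be its mean in this model. By exploration, conditioning on finitely many early clusters turns them into ghosts and produces a new state.

The function $\bar F_t$ is smooth in $\nu$. Its $k$th derivative $D^k\bar F_t$ is a function of $k$ ghost indices and $k$ positions $x_1,\dots,x_k$. A ghost of small mass $u$ receives an edge with probability $O(u)$. Unless it receives two, it only adds its own mass to a cluster. Since $k\ge2$ in \eqref{eq:obs}, it follows that
\begin{equation}\label{eq:vanish}
\text{the first derivative of $\bar F_t$ in $\nu_i$ vanishes when $\nu_i=0$.}
\end{equation}

For a function $\varphi(x_1,\dots,x_k)$, let $|\varphi|$ be the supremum of $|\nabla^a\varphi|/\prod_lw(x_l)$. The supremum is over positions, over ghost indices if there are any, and over derivatives $\nabla^a$ of total order $0$, $1$ or $2$ acting only on central variables. Let $c_2$ and $c_3$ be the second and third derivatives of $\bar F_t$ at the state with $\rho=1$ and one ghost of zero mass. Define
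\begin{align*}
n_4&=\sup_{\rho,\nu}|D^4\bar F_t(\rho;\nu)|/W(\nu), & n_3&=\sup_{\rm central}\big(|\nabla c_3|+|\nabla^2c_3|\big),\\
n_2&=\sup_{\rm central}|\nabla^2c_2|, & n_0&=|c_2|+|c_3|,
\end{align*}
where $n_2$ and $n_3$ use ordinary absolute values. We call $F$ \emph{reduced at time $t$} if it is invariant under $x\mapsto-x$ and $c_2(0,0)=c_3(0,0,0)=0$.

The next lemma shows that the fourth derivative also controls the dependence on the obstacle.

\begin{lemma}\label{lem:taylor}
Write
\[\bar F_t(\rho;\nu)=\bar F_t(\rho;\varnothing)+\sum_i\Big(\tfrac12c_2(\nu_i,\nu_i)+\tfrac16c_3(\nu_i,\nu_i,\nu_i)\Big)+\mathcal R(\rho;\nu).\]
Then $|D^k\mathcal R|\lesssim n_4W_*(\nu)(1+\hit(\rho))$ for $0\le k\le3$.
\end{lemma}
\begin{proof}
For $\rho=1$ this is Taylor's formula, since \eqref{eq:vanish} removes all other terms of order at most three.

Let $\Phi$ be one of the normalized components of $D^2\bar F_t$, with the ghost indices and positions fixed. Merge two further ghosts $\mu,\mu'$. The change in $\Phi$ vanishes if $\mu=0$ or $\mu'=0$, so it is at most $Cn_4W\|\mu\|\|\mu'\|$, with $W$ evaluated at the total mass. By \eqref{eq:vanish}, creating a ghost $\mu$ changes $\Phi$ by at most $Cn_4W\|\mu\|^2$.

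Now raise $\rho$ linearly to $1$. The derivative of $\Phi$ is the integral, against $\lambda(1-\rho(z))\,dz$, of the mean effect of adding a vertex at $z$. Explore its early cluster $b$, and let $b_i$ be the components of $b$ without $z$. The unexplored part has the same law with and without $z$. By the previous paragraph, the conditional effect is at most
\[Cn_4W(\nu)W(b)\Big(\|b\|^2-\sum_i\|b_i\|^2\Big)\le Cn_4W(\nu)\Big(f(b)-\sum_if(b_i)\Big).\]
The last bracket is the effect of adding $z$ on $\sum_bf(b)$. Integrating gives
\[|\Phi(\rho;\nu)-\Phi(1;\nu)|\le Cn_4W(\nu)\,\hit(\rho).\]
This proves the case $k=2$. The cases $k<2$ follow by integration from $\nu=0$. For $k=3$, some variable $x$ carries no spatial derivative. Replace the mass derivative in that variable by a difference with increment $\delta_x/w(x)$. The error is at most $Cn_4W(\nu)$, and the case $k=2$ applies.
\end{proof}

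\subsection{The contraction estimate}

We express $D^k\bar F_t$ through $\bar F_{t'}$. Add masses $u_l\delta_{x_l}$, $1\le l\le k$, to given ghosts, and differentiate once in each $u_l$ at zero. We call the indices $l$ \emph{legs}. Given the $t'$-early clusters, with the ghosts and their medium edges included, Russo's formula gives a sum of terms in which each leg is of one of three types:
\begin{itemize}
\item a \emph{direct} leg differentiates in the mass $K^{-\theta}\delta_{x_l}$ added to the cluster of its ghost;
\item an \emph{attached} leg chooses a cluster $b$ with weight $\eps b(q^{x_l})$, and takes the difference produced by an edge from its ghost to $b$;
\item two \emph{paired} legs take the difference produced by an edge between their ghosts, with weight at most $\eps j(x_l,x_{l'})$.
\end{itemize}
We call this the \emph{leg expansion}. In each term, condition on the clusters of the ghosts and on the chosen clusters. The derivatives and differences then act on $\bar F_{t'}$, with a common obstacle $\rho'$.

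A leg is \emph{free} if it is direct, or if it is the only leg attached to a cluster containing no ghost. The number of \emph{coincidences} counts one for each pair, one for each leg attached to the cluster of a ghost, and $i-1$ for each other cluster carrying $i\ge2$ legs. A term with $m$ coincidences has at least $k-2m$ free legs.

\begin{lemma}\label{lem:step}
Let $F$ be reduced at time $t'$. Write $n_i'$ for its norms at time $t'$, and $n_i$ for those at time $t$. Then, with $e=\eps K^Cn_0'$,
\begin{align*}
n_4&\lesssim(K^{-4}+\eps K^C)\,n_4'+e, & n_3&\lesssim K^{-3-1/\alpha}n_3'+K^Cn_4'+e,\\
n_2&\lesssim K^{-2-2/\alpha}n_2'+K^C(n_3'+n_4')+e, & n_0&\lesssim K^C(n_2'+n_3'+n_4')+e .
\end{align*}
\end{lemma}
\begin{proof}
Spatial derivatives in a central $x_l$ fall on $q^{x_l}$, on the weight of a pair, or on a central variable of $\bar F_{t'}$. They preserve all the bounds below. We omit the factor $w(x_l)$ carried by each leg.

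{\bf The clusters of the ghosts.} Let $\Gamma$ be their total mass measure at time $t'$. We claim that
\begin{equation}\label{eq:ghost}
\E[\Gamma(q)^iW_*(\Gamma)]\lesssim W(\nu)\quad(i=0,1),\qquad\E[\Gamma(q)^iW_*(\Gamma)]\lesssim K^CW(\nu)\quad(i\le4).
\end{equation}
Explore the neighbours of the ghosts one at a time. This shows that $\Gamma$ is dominated by $K^{-\theta}\sum\nu_i$ plus a Poisson sum $\Gamma_0$ of independent clusters, with intensity $\Pi\lesssim\|\nu\|\int q(y)\N_y\,dy$.

Let $\varphi=\log W_*$ and $a=K^{-1/2}\|\nu\|$. By concavity, for $u\ge a$,
\[e^{\varphi(u+m)}-e^{\varphi(u)}\le e^{\varphi(u)}\varphi'(a)\,m\,e^{\varphi(m)} .\]
Raising the Poisson intensity from $0$ to $\Pi$ and using \eqref{eq:reg}, we obtain
\[\E e^{\varphi(a+\|\Gamma_0\|)}\le\exp\big(\varphi(a)+\varphi'(a)\,\Pi[\|b\|W_*(b)]\big)\le e^{2\varphi(a)}\le W(\nu)^{1/2}.\]
This proves the case $i=0$, with room to spare. For $i=1$, the Mecke formula and the second bound in \eqref{eq:reg} give an extra factor $\lesssim\|\nu\|$. For larger $i$, use $q\le K^2$.

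{\bf The fourth derivative.} The difference associated with a free leg attached to $b$ is the integral of a derivative, obtained by moving the mass of $b$ continuously to the cluster of its ghost. It contributes a factor $2\|b\|$. Expand the differences of the other legs into sums of values. A term with $k'$ free legs is then bounded in terms of $D^{k'}(\bar F_{t'}-\bar F_{t'}(\rho';\varnothing))$.

Explore the clusters of the ghosts first, and then the chosen clusters in turn. By \eqref{eq:reg} and \eqref{eq:ghost}, each free leg contributes $\lesssim K^{-1}$. A single coincidence contributes $\lesssim\eps$, and two or more contribute $\lesssim\eps^2K^C$.

If there is no coincidence, then $k'=4$, and we get $K^{-4}n_4'W(\nu)$. Otherwise Lemma~\ref{lem:taylor} bounds the derivative by
\[W_*\cdot\big(n_0'+n_4'+n_4'\,(\hit(\rho')-\hit(\rho))+n_4'\,\hit(\rho)\big).\]
Write $\hit(\rho')-\hit(\rho)$ as a sum of increments, one for each exploration. For a given increment, bound the later explorations uniformly in the obstacle, and apply Lemma~\ref{lem:fkg}; the weight of each exploration is increasing. The first three summands thus contribute $\lesssim\eps K^C(n_0'+n_4')W(\nu)$.

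For the last summand we use \eqref{eq:old}. A term with one coincidence has at least two free legs. The total coefficient of $n_4'W(\nu)$ is therefore
\[\lesssim(\eps K^{-2}+\eps^2K^C)\,\eps^{-1}K^{-2}\le K^{-4}+\eps K^C .\]
This proves the bound on $n_4$.

{\bf The second and third derivatives.} Now $\rho=1$, there is one ghost, and $\nu=0$. By the same estimates, the terms with a coincidence and the remainder $\mathcal R$ of Lemma~\ref{lem:taylor} together contribute $\lesssim e+K^Cn_4'$.

It remains to apply $k$ free legs to the polynomial in Lemma~\ref{lem:taylor}. For $k=3$ the result is $c_3'(b_1,b_2,b_3)$, where $b_l$ is the chosen cluster or the direct mass. For $k=2$ it is $c_2'(b_1,b_2)$ plus terms involving $c_3'$. Since $F$ is reduced, $c_3'$ vanishes at the origin and $c_2'$ vanishes there to second order. So in the central region, $c_k'$ and its first two derivatives are $\lesssim n_k'$. The contribution of the other positions is a negligible multiple of $n_0'$, by Lemma~\ref{lem:reg}. In particular, the terms involving $c_3'$ for $k=2$ are $\lesssim K^Cn_3'+e$.

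In $c_k'(b_1,\dots,b_k)$ we now replace the distinct clusters by independent ones. By Lemma~\ref{lem:basic}, the difference of the two moment measures is positive. Its weighted mass is bounded by terms in which two clusters coincide, so the error is $\lesssim e$. Next, replace the two-point measure of early clusters by $\tau_{t'}$ restricted to displacements at most $A/3$. The error is negligible, by the bound on $a_{t'}$ and Lemma~\ref{lem:reg}.

What remains is $c_k'(U_{x_1},\dots,U_{x_k})$, where $U_x$ is a deterministic measure on $B_{A/2}$ of mass $\lesssim K^{-1}w(x)$. This proves the bound on $n_0$. For central $x$, the measure $U_x$ is the translate of $U_0$ by $K^{-1/\alpha}x$. Each spatial derivative therefore gains a factor $K^{-1/\alpha}$, which proves the bounds on $n_3$ and $n_2$.
\end{proof}

Let $S_k^t=\sum_b|b|^k$, summed over all clusters at time $t$. We regard it as the integral of the translates of $\sum_bb(\varpi)|b|^{k-1}$. Its norms, and $\cO_0(S^t_k)$, converge absolutely by exponential decay.

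For this observable, central ghosts have no edges. So in the central region, $(c_2,c_3)$ equals $(2,0)$ for $S_2^t$ and $(0,6)$ for $S_3^t$. The leg expansion also applies with the ordinary clusters at the terminal time of an observable, the differences acting on the observable itself. As $S_k^t$ has degree at most three, every nonzero term of its fourth derivative contains a coincidence. Hence, for $k=2,3$,
\begin{equation}\label{eq:Sk}
n_2(S_k^t)=n_3(S_k^t)=0,\qquad n_4(S_k^t)\le\eps K^C,\qquad n_0(S_k^t)\le K^C .
\end{equation}

Fix $C_1$ larger than the exponents $C$ in Lemma~\ref{lem:step} and \eqref{eq:Sk}, and put $B=K^{2C_1+4}$. We define
\[\|F\|_t=n_4+B^{-1}n_3+B^{-2}n_2+B^{-3}n_0,\qquad F^\flat=F-\tfrac12c_2(0,0)S_2^t-\tfrac16c_3(0,0,0)S_3^t .\]
If $F$ is even, then $F^\flat$ is reduced at time $t$.

\begin{proposition}\label{prop:contract}
If $\delta$ is small and $F$ is reduced at time $t'$, then $\|F^\flat\|_t\le\frac12K^{-d/\alpha}\|F\|_{t'}$.
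\end{proposition}
\begin{proof}
Lemma~\ref{lem:step} and \eqref{eq:Sk} give
\[\|F^\flat\|_t\lesssim\big(K^{-4}+K^{-3-1/\alpha}+K^{-2-2/\alpha}+\eps K^C\big)\|F\|_{t'} .\]
Choose $\delta$ so that $\eps K^C\le K^{-4}$. Since $\alpha<1.69$, the right side is $\lesssim K^{-3.1}\|F\|_{t'}$.
\end{proof}

\section{The monotonicity argument}\label{sec:mono}

We measure the effect of $\cO_0$ on scale $r_t$ by
\[\Lambda_t=\eps\,r_t^d\,\sup\big\{|\cO_0(F)|:\ F\text{ reduced at time }t,\ \|F\|_t\le1\big\}.\]
This is finite. Indeed, each term of $\cO_0$ adds mass to, or merges, finitely many early clusters in the bounded set $\Omega_t$, and Lemma~\ref{lem:taylor} applies. Put
\[\xi(t)=\dot m_2(t),\qquad\zeta(t)=\dot g_t/g_t,\qquad\Theta_t=\Lambda_t+|\xi(t)|+|\zeta(t)|.\]
By \eqref{eq:dil}, $\eps r_t^d\,\cO_0(S_k^t)=-\alpha\dot m_k(t)$. Moreover $|\dot m_2|+|\dot m_3|\asymp|\xi|+|\zeta|$. Taking the even part of $F$ and subtracting multiples of $S_2^t$ and $S_3^t$, we find that for every observable with terminal time at least $t$,
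\begin{equation}\label{eq:dual}
\eps\,r_t^d\,|\cO_0(F)|\le K^C\Theta_t\|F\|_t .
\end{equation}
Proposition~\ref{prop:contract} gives in the same way
\begin{equation}\label{eq:LY}
\Lambda_{t+T}\le\tfrac12\Lambda_t+B_1\big(|\xi(t)|+|\zeta(t)|\big),\qquad B_1=K^C .
\end{equation}

\begin{lemma}\label{lem:lin}
For $s\in[t,t+T]$,
\[|\dot\xi(s)-(2m_2(s)-1)\xi(s)|+|\dot\zeta(s)|\le\eps^{1/3}K^C\Theta_t .\]
\end{lemma}
\begin{proof}
Let $F_s$ be a fixed expression in the units of time $s$. By \eqref{eq:dil} and \eqref{eq:dual},
\begin{equation}\label{eq:ds}
\Big|\frac d{ds}\E F_s\Big|\le\eps^{-1}K^C\Theta_t\int\|F_s^z\|_t\,dz,
\end{equation}
with $z$ in the units of time $s$. Let $X_j=\eps\sum_bb(\varpi)|b|^j$ for $j=1,2$, so that $\E X_j=m_{j+1}$. The leg expansion and exponential decay give $\|X_j^z\|_t\le\eps K^Ce^{-c|z|}$. Hence $|\dot m_{j+1}(s)|\le K^C\Theta_t$.

Since $p=\varpi*\varpi$, we have $R_j=\E F$ with
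\[F=\eps^2\sum_bb(\varpi)^2|b|^{j+1}-(X_j-m_{j+1})(X_1-m_2).\]
The derivative of $\E F$ in the two centring constants vanishes, so we may freeze them when computing $\dot R_j$.

Apply the leg expansion to $F^z$. Adding masses and edges changes $X_j$ by $\eps Y_j$, where $Y_j$ is a polynomial of degree at most three in the clusters involved. So $F$ changes by
\[-\eps Y_1(X_j-m_{j+1})-\eps Y_j(X_1-m_2)+\eps^2Y,\]
with $Y$ another polynomial in those clusters. The last term contributes at most $\eps^2K^C$ to the norm. In $n_4$ the first two terms require a coincidence. Since $X_1$ and $X_j$ have moments bounded by $K^C$ times a polynomial in $\|\nu\|$, they too contribute at most $\eps^2K^C$. In $c_2$ and $c_3$ there is no obstacle and no ghost mass. There \eqref{eq:conc} gives $\operatorname{Var}X_j\le C\eps$, and Cauchy--Schwarz gives the bound $\eps^{3/2}K^C$. In these steps, sums over the chosen clusters have moments at most $K^C$, by \eqref{eq:sandwich}.

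Every term also requires a cluster joining $B_2$ to the unit ball around $-z$. So $\|F^z\|_t\le K^C\min\{\eps^{3/2},e^{-c|z|}\}$, and \eqref{eq:ds} gives $|\dot R_j|\le\eps^{1/3}K^C\Theta_t$. Now differentiate \eqref{eq:flow}, and use $R_j=O(\eps)$.
\end{proof}

\begin{proposition}\label{prop:sum}
If $\delta$ is small, then $\sum_{n\ge0}\Theta_{t_0+nT}<\infty$.
\end{proposition}
\begin{proof}
Use the subscript $n$ for values at time $t_0+nT$, and set
\[Z_n=\max\{|\xi_n|,\ |\zeta_n|,\ \Lambda_n/(10B_1)\}.\]
By \eqref{eq:LY} and Lemma~\ref{lem:lin}, for $\delta$ small and $s$ in the $n$th interval,
\[\Lambda_{n+1}/(10B_1)\le0.7Z_n,\qquad|\xi_{n+1}|\ge4|\xi_n|-0.1Z_n,\qquad|\zeta(s)-\zeta_n|\le0.1Z_n .\]
If some $Z_n$ vanishes, so do all later ones, again by \eqref{eq:LY} and Lemma~\ref{lem:lin}. Assume that none does.

If $Z_n=|\xi_n|$, then $Z_{n+1}=|\xi_{n+1}|\ge3Z_n$, and $\xi$ is unbounded. This contradicts \eqref{eq:flow}, so it never happens.

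Suppose that $Z_n=|\zeta_n|$ for some $n$. Then $|\zeta_{n+1}|\ge0.9Z_n$, so $Z_{n+1}=|\zeta_{n+1}|$. By induction, $\zeta$ keeps its sign from then on, and $|\zeta|\ge0.9Z_k$ throughout the $k$th interval for every $k\ge n$. But $\zeta$ is the derivative of the bounded function $\log g_t$. Hence $\sum Z_k<\infty$.

In the remaining case, $Z_n=\Lambda_n/(10B_1)$ for all $n$, and $Z_n$ decays geometrically.
\end{proof}

We now fix $\delta$, $\eps$ and $L$. In the next lemma, constants may depend on them. For nonnegative $\phi_1,\dots,\phi_n\in C_c^\infty(\R^d)$ and a partition $\pi$ without singletons, let
\[F[\phi]=\prod_{I\in\pi}\sum_b\prod_{i\in I}b(\phi_i).\]
Let $\Phi_t[\phi]$ be its mean in the units of time $t$, with all edges present. It is bounded in $t$, by \eqref{eq:sandwich} and \eqref{eq:infty}.

\begin{lemma}\label{lem:macro}
Let $(f_u)_{0\le u\le1}$ be a smooth path of M\"obius transformations, such that the functions $\phi^u_i=|f_u'|^D\phi_i\circ f_u$ are supported in a common ball. Then, for large $t$,
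\[\sup_u\big|\Phi_t[\phi^u]-\Phi_t[\phi^0]\big|\le C\,\mathsf e(t),\qquad\mathsf e(t)=\sum_{s\in t_0+T\mathbb N,\ s\ge t-T}e^{-c(s-t)}\Theta_s .\]
\end{lemma}
\begin{proof}
Let $F=F[\phi^u]$ have a finite terminal time $t_1>t$, and put $R_1=r_{t_1}/r_t$. We work in the units of time $t$, where $|\sigma(z)|\le C(1+|z|)$. Let $\phi$ be a bounded, compactly supported majorant of all the test functions. We bound the two terms of \eqref{eq:ward}.

In $\mathcal I_\sigma(F)$, the new edge joins two distinct clusters, each carrying a factor $b(\phi)$. Edges beyond distance $R_1^{1.1}$ contribute $o(1)$, by Cauchy--Schwarz and \eqref{eq:tau}. For the others, \eqref{eq:sandwich} and the first bound of Lemma~\ref{lem:infty} give $CR_1^{1.1-1.8\alpha}$. Since $\alpha>2/3$, we get $\mathcal I_\sigma(F)\to0$ as $t_1\to\infty$.

For the other term we choose a time $s=s(z)\in t_0+T\mathbb N$, and put $R=r_s/r_t$. If $|z|$ is below a large constant, $s$ is the last such time before $t$. Otherwise it is the last one with $s\le t_1$ and $2AR\le|z|$. Then $R\asymp\min\{1+|z|,R_1\}$, and in the second case the ball $\Omega_s$ centred at $z$ misses the support of $\phi$. We claim that
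\begin{equation}\label{eq:macro}
\|F^z\|_s\le CR^{-1.3}e^{-c|z|/R_1}.
\end{equation}

By \eqref{eq:j}, a unit of weighted ghost mass at time $s$ joins a cluster $b$ at rate at most $Cb(\tilde q)$, where
\[\tilde q(y)=R^{-D}(1+|y-z|/R)^{-d-\alpha}\one_{|y-z|\le CR_1}.\]
Write $F$ as a sum, over $n$-tuples of marked points, of connection indicators. Apply the leg expansion at time $t_1$, and consider the clusters of the graph without ghosts. In a nonzero term, a cluster with a leg or a marked point must have a second leg, a second marked point, or an edge to a ghost. We bound the probability of such an edge by $C\|\nu\|b(\tilde q)$. By \eqref{eq:sandwich}, each term is at most a polynomial in $\|\nu\|$ times a product of factors
\[\E\sum_bb(\phi)^ib(\tilde q)^j,\qquad i+j\ge2 .\]
These are bounded, by \eqref{eq:infty} and H\"older's inequality. This proves \eqref{eq:macro} for bounded $z$.

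If $\Omega_s$ misses the support of $\phi$, then $F$ can change only when two distinct clusters with marked points become connected through the ghosts. So at least two factors have $i,j\ge1$. By \eqref{eq:tau},
\[\E\sum_bb(\phi)b(\tilde q)\le CR^{-\Delta}e^{-c|z|/R_1}.\]
By H\"older's inequality, each of the two factors is at most a constant times the power $0.99$ of this bound. Since $1.98\Delta>1.3$, this proves \eqref{eq:macro}.

By \eqref{eq:dual}, the first term of \eqref{eq:ward} is now at most
\[C\int(1+|z|)\,R^{-d-1.3}\,\Theta_{s(z)}\,e^{-c|z|/R_1}\,dz\le C\,\mathsf e(t).\]
Integrate in $u$, and let $t_1\to\infty$ by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:main2}]
{\bf Convergence.} By Proposition~\ref{prop:sum}, $\mathsf e(t)\to0$, and $\mathsf e$ is summable along the integers. A dilation of the test functions is a shift of $t$. Lemma~\ref{lem:macro} thus gives $|\Phi_{t+u}[\phi]-\Phi_t[\phi]|\le C\mathsf e(t)$ for $0\le u\le1$. So $\Phi_t[\phi]$ converges.

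Sums over distinct clusters are linear combinations of the observables $F[\phi]$, so their means converge too. The contribution of tuples with a repeated vertex vanishes in the limit. Indeed, the mass of a vertex tends to zero, and the sum of the squared vertex masses per unit volume is $O(r_t^{-\alpha})$. By the Mecke formula, the remaining part is a constant multiple of $r_t^{n\Delta}\int P_\pi(r_tx)\prod\phi_i(x_i)\,dx$. This proves vague convergence.

{\bf Covariance.} Invariance under isometries is exact, so let $f$ preserve orientation. By a partition of unity, it suffices to prove \eqref{eq:cov} for test functions supported near a given $n$-tuple. The sphere with finitely many points removed is connected, and so is the group of orientation-preserving similarities. Hence there is a smooth path from the identity to $f$ along which $f_u(\infty)$ avoids these $n$ points. Lemma~\ref{lem:macro} gives \eqref{eq:cov}.

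{\bf Two and three points.} The restriction of $\cT_\pi$ to each diagonal is covariant. On the full diagonal it is a multiple of Lebesgue measure, and it vanishes because $nD\ne d$. On $\{x_1=x_2\ne x_3\}$, covariance under similarities makes it a multiple of a power of $|x_1-x_3|$. It then vanishes by covariance under inversion, since the two points have different weights. The M\"obius group is transitive on distinct pairs and on distinct triples, so the densities have the stated form.

Let $k\in\{2,3\}$, and let $\phi$ be a fixed bump function equal to $1$ on a large ball. In $(t,\eps)$-units, $\eps\,\E\sum_bb(\phi)^k$ lies between two positive constants depending only on $d$ and $p$. The upper bound is \eqref{eq:infty}. The lower bound follows by keeping only the edges present at time $t$, and using Proposition~\ref{prop:weak}. Since $C_3^2/C_2^3$ does not depend on the unit of mass, it is of order $\eps^{-2}/\eps^{-3}=\eps$. This completes the proof of Theorem~\ref{thm:main}.

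{\bf Cluster measures.} Weight the $k$th factorial moment measure of the point process in Theorem~\ref{thm:main2} by $\prod_{i\le k}\|v_i\|_1^2$. By \eqref{eq:sandwich} and \eqref{eq:infty}, the resulting finite measures have uniformly bounded exponential moments. Their moments are means of sums over distinct clusters, which converge. So the measures converge weakly, to limits determined by the $\cT_\pi$.

By \eqref{eq:sandwich}, the $k$th factorial moment of the number of points outside a fixed neighbourhood of $0$ is at most $C^k$. The factorial moment measures therefore determine the limit, and the point processes converge in law. The invariance of the limit follows from \eqref{eq:cov}.
\end{proof}

\end{document}
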